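\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage[round]{natbib}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\pr}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cov}{\operatorname{cov}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\rmd}{\mathrm d}

\begin{document}
\title{The Koml\'os--Major--Tusn\'ady rate for H\"older functions of geometrically ergodic Markov chains}
\author{Claude}
\date{Autonomous unpublished manuscript}
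\maketitle

\begin{abstract}
We study a bounded, vector valued time series which is a H\"older function of the whole trajectory of a Markov chain. Under the geometric drift condition, we prove that its partial sums can be approximated by a Brownian motion with an almost sure error $O(\log n)$. This order is exact whenever the limiting covariance is not zero. The result applies to H\"older observables of the doubling map, of nonuniformly expanding maps with exponential return times and of dispersing billiards, for which the best rate known to us was $O(\log^2 n)$, for real valued observables. The proof combines regeneration with a strong approximation theorem for independent blocks which is stable under bounded perturbations.
\end{abstract}

\section{Introduction}

Let $\{X_j,j\in\Z\}$ be a stationary, centered time series with values in $\R^d$ and set $S_n=X_1+\dots+X_n$. The almost sure invariance principle holds with rate $a_n$ if, on an extension of the probability space, there is a Brownian motion $B$, with a possibly singular covariance matrix, such that
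\begin{align}\label{eq:asip}
 S_n=B(n)+O(a_n)\quad\text{a.s.}
\end{align}
For i.i.d.\ variables with an exponential moment one can take $a_n=\log n$. This is due to \cite{kmt} for $d=1$, and the multivariate case was treated by \cite{einmahl} and \cite{zaitsev98}. Summands with different laws are covered by \cite{sakhanenko} and \cite{zaitsev01}.

Much work has been devoted to recovering this rate under dependence. Polynomial rates were obtained by \cite{ps}, by \cite{mn} for nonuniformly hyperbolic maps, and by \cite{gouezel}, who reached $n^{1/4+\epsilon}$ in every dimension. \cite{blw} proved the rate $o(n^{1/p})$ for functions of i.i.d.\ sequences with $p$ moments, and \cite{kw} extended it to vectors. For dynamical systems with exponential return times, \cite{korepanov} obtained $o(n^\epsilon)$ and \cite{cdkm} obtained $O(\log^2n)$, both for $d=1$; see also \cite{cdm}. The rate $\log n$ is known when the series splits exactly into i.i.d.\ cycles. \cite{mr} proved it for a bounded real function of the current state of a geometrically ergodic chain with a one step minorization, and \cite{bs} for vector valued regenerative processes. For series with infinite memory the question has, to our knowledge, remained open, even for the sums $\sum_{j\le n}f(2^jx \bmod 1)$ with a general H\"older function $f$.

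The difficulty is the following. When the memory decays geometrically, independence can be obtained only between blocks of length at least of order $\log n$. The error in Sakhanenko's theorem is $\log n$ multiplied by the size of the summands, so applying it to such blocks loses a power of $\log n$.

In this paper we remove this loss. Theorem~\ref{theo:main} gives (\ref{eq:asip}) with $a_n=\log n$, in every dimension, for bounded H\"older functions of the trajectory of a chain which satisfies the geometric drift condition.

One step of our proof is regeneration, also used by \cite{ksw} for tail array sums. They cut a sum at the regeneration times of the split chain, control the part inside a cycle by the drift condition and treat the rest by independence. One drift condition then replaces a list of conditions on blocks. In our problem the cycles still interact through the observable. We therefore regenerate a second time, so that the interaction across every cut is bounded by a deterministic constant. It remains to show that bounded interactions cost nothing. This is the role of Theorem~\ref{theo:blocks}: independent vectors with covariance of order $K\asymp\log n$, each within bounded distance of a vector whose cumulant generating function is $O(K)$ on a fixed complex ball, can be approximated with error $O(K)$.

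Several other ingredients are borrowed. The dyadic scheme is that of \cite{kmt}. Smoothing by a partial Gaussian replacement goes back to \cite{sakhanenko}, and nearly Gaussian summands with smooth laws were studied by \cite{gz}. We replace quantile inequalities by bounds on score functions, in the spirit of \cite{chatterjee}. Conditioning on alternate blocks and regrouping the conditional variances is a device of \cite{blw}, and the final change of time is that of \cite{mr}.

Section~\ref{sec:results} states the results, their applications and a matching lower bound. Independent blocks are treated in Section~\ref{sec:blocks}, functions of i.i.d.\ sequences in Section~\ref{sec:shift} and Markov chains in Section~\ref{sec:markov}. Tools on couplings are collected in the Appendix.

\section{Main results}\label{sec:results}

We consider a series of the form $X_j=g((Y_{j+i})_{i\in\Z})$, where $\{Y_j,j\in\Z\}$ is a Markov chain with kernel $P$ on a Polish space $E$ and $g:E^\Z\to\R^d$ is measurable.

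\begin{hypothesis}\label{hypo:drift}
\begin{enumerate}[(i)]
\item The chain is stationary, $g$ is bounded and $\E[X_0]=0$.
\item There are a measurable function $V:E\to[1,\infty)$, a measurable set $A$ on which $V$ is bounded, and constants $\gamma\in(0,1)$, $b>0$ such that
\begin{align}\label{eq:drift}
PV\le\gamma V+b\mathbf 1_A\;.
\end{align}
\item For some $m\ge1$, $\epsilon>0$ and probability measure $\nu$, we have $P^m(y,\cdot)\ge\epsilon\nu$ for all $y\in A$.
\item There are $C>0$ and $\theta\in(0,1)$ such that $|g(y)-g(y')|\le C\theta^r$ whenever $y$ and $y'$ coincide on an interval $[i_-,i_+]\ni0$ and $y$ visits $A$ at least $r$ times in each of $[i_-,0]$ and $[0,i_+]$.
\end{enumerate}
\end{hypothesis}

\subsection{Strong approximation of the partial sums}

\begin{theorem}\label{theo:main}
Let Assumption~\ref{hypo:drift} hold. On an extension of the probability space there is a Brownian motion $B$ in $\R^d$ such that
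\[
S_n=B(n)+O(\log n)\quad\text{a.s.}
\]
\end{theorem}

The covariance matrix $\Sigma$ of $B(1)$ is necessarily that of the central limit theorem for $S_n$. We will deduce Theorem~\ref{theo:main} from the next result, in which the summands may be unbounded.

\begin{theorem}\label{theo:shift}
Let $\{\varepsilon_j,j\in\Z\}$ be i.i.d.\ with values in a measurable space $\mathsf A$, and let $X_j=\varphi((\varepsilon_{j+i})_{i\in\Z})$ with $\varphi:\mathsf A^\Z\to\R^d$ measurable. Assume that $\E[X_0]=0$, that $\E[e^{t|X_0|}]<\infty$ for some $t>0$, and that for some $C_0>0$, $\theta\in(0,1)$ and all $r\ge0$,
\begin{align}\label{eq:holder}
|\varphi(x)-\varphi(x')|\le C_0\theta^r\quad\text{whenever } x_i=x_i'\text{ for }|i|\le r\;.
\end{align}
Then $\Sigma=\lim n^{-1}\cov(S_n)$ exists and (\ref{eq:asip}) holds with $a_n=\log n$ and covariance $\Sigma$. Moreover, there are $C,c>0$ such that for every $n\ge2$ and $x\ge C\log n$, one can construct a Brownian motion $B$ with covariance $\Sigma$ such that
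\begin{align}\label{eq:finite}
\pr\Big(\max_{k\le n}|S_k-B(k)|>x\Big)\le e^{-cx}\;.
\end{align}
\end{theorem}

\subsubsection*{Comments on the assumptions}
No smoothness, nonlattice or nondegeneracy condition is imposed, and the order $m$ of the minorization is arbitrary. Condition (iv) holds if $g$ is H\"older in the usual sense (\ref{eq:holder}). It is weaker, since $g$ is not required to forget anything during an excursion outside $A$, and this is what nonuniformly expanding maps need. The coupling in (\ref{eq:finite}) depends on $x$: we do not claim an exponential inequality valid for all $x$ under a single coupling.

\subsection{Applications}

\begin{example}[Additive functionals]
If $X_j=f(Y_j)-\E[f(Y_0)]$ with $f:E\to\R^d$ bounded, then (iv) is automatic. Theorem~\ref{theo:main} thus extends the almost sure rate of \cite{mr} to all $d$ and $m$. For $m>1$ the cycles are only $1$-dependent; polynomial rates in this case are given by \cite{bv}.
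\end{example}

\begin{example}[The doubling map]
Let $U$ be uniform on $[0,1]$ and let $f:[0,1]\to\R^d$ be H\"older with integral zero. As a function of the binary digits of $U$, $X_j=f(2^jU\bmod1)$ satisfies (\ref{eq:holder}). Hence $\sum_{j\le n}f(2^jU\bmod 1)=B(n)+O(\log n)$ a.s.
\end{example}

More generally, let $T$ be a nonuniformly expanding map of a bounded metric space $M$, in the sense of \cite{cdkm}. Thus $T$ has an induced map with countably many full branches, uniform expansion and bounded distortion. Let $\mu$ be the associated invariant probability measure.

\begin{corollary}\label{cor:maps}
Assume that the return time of the induced map has an exponential moment. For every H\"older function $f:M\to\R^d$ with $\int f\,\rmd\mu=0$, the series $X_j=f\circ T^j$ on $(M,\mu)$ satisfies (\ref{eq:asip}) with $a_n=\log n$.
\end{corollary}

\begin{proof}
We use the following representation, due to \cite{korepanov} and also used in \cite{cdkm}. There are a countable set $\mathcal W$, a probability $p$ on $\mathcal W$ and a function $H:\mathcal W\to\{1,2,\dots\}$ with $\sum_wp(w)e^{tH(w)}<\infty$ for some $t>0$. They define a stationary chain on $E=\{(w,l):0\le l<H(w)\}$, which moves from $(w,l)$ to $(w,l+1)$ if $l<H(w)-1$, and otherwise to $(w',0)$ with probability $p(w')$. There is a map $\Pi$ from the one-sided trajectories of this chain to $M$ which sends their law to $\mu$ and intertwines the shift and $T$. Finally, the distance between $\Pi(y)$ and $\Pi(y')$ decays geometrically in the number of visits to $\{l=0\}$ in the common initial segment of $y$ and $y'$.

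Take $A=\{l=H(w)-1\}$ and $V(w,l)=e^{t(H(w)-l)}$. Then $PV=e^{-t}V$ outside $A$, while on $A$ the functions $V$, $PV$ and the measure $P(y,\cdot)$ are constant. This gives (ii) and (iii). Visits to $A$ and to $\{l=0\}$ alternate, so $g=f\circ\Pi$ satisfies (iv) on the possible trajectories. McShane's formula, applied to each coordinate, extends $g$ to all sequences with the same property.
\end{proof}

\begin{remark}
Consider a hyperbolic map modelled by a tower of \cite{young} with exponential tails. On the tower, a H\"older observable differs by a bounded coboundary from a H\"older observable of the expanding quotient; see \cite{mn} and \cite{korepanov}. Corollary~\ref{cor:maps} therefore also gives the rate $\log n$ for these maps, in particular for Axiom~A attractors and for the dispersing billiard maps of \cite{young}.
\end{remark}

\subsection{A lower bound}

The classical Erd\H os--R\'enyi argument shows that the rate is exact for every nondegenerate bounded series.

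\begin{proposition}
Assume that $|X_j|\le C_0$ and let $B$ be any Brownian motion on the same space, with covariance $\Sigma\ne0$. Then $\liminf_{n}(\log n)^{-1}\max_{k\le n}|S_k-B(k)|>0$ a.s.
\end{proposition}

\begin{proof}
Choose a unit vector $u$ with $\sigma^2=u^\top\Sigma u>0$, and set $L=\lfloor a\log n\rfloor$ with $a=\sigma^2/(4C_0^2)$. Each of the $\lfloor n/L\rfloor$ independent increments $u\cdot\{B(iL)-B((i-1)L)\}$ exceeds $\sigma\sqrt{L\log n}$ with probability $n^{-1/2+o(1)}$. By the Borel--Cantelli lemma, one of them does so for all large $n$. The corresponding increment of $S$ has norm at most $C_0L$, and $\sigma\sqrt{L\log n}-C_0L\sim\sigma^2(4C_0)^{-1}\log n$.
\end{proof}

\section{Strong approximation for independent blocks}\label{sec:blocks}

Fix $c_0\ge1$. The following class describes sums of $K$ weakly dependent terms.

\begin{definition}
A centered random vector $Z$ in $\R^d$ belongs to $\mathcal Z(K,c_0)$ if $\cov(Z)\ge(K/c_0)\Id$ and, for $z\in\mathbb C^d$ with $|z|<1/c_0$, $\E[e^{z\cdot Z}]$ exists and equals $e^{\Lambda(z)}$, where $\Lambda$ is analytic, $\Lambda(0)=0$ and $|\Lambda|\le c_0K$.
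\end{definition}

In this section the positive constants $C$, $c$ and those implicit in $O(\cdot)$ depend only on $d$ and $c_0$, and may change from line to line. We consider sequences of length $N$ and always assume that
\begin{align}\label{eq:K}
K\ge C_*\log(2N)\;,
\end{align}
where $C_*$ is a large constant, chosen last. An event is \emph{negligible} if its probability is at most $e^{-cK}$. By (\ref{eq:K}), factors which are polynomial in $N$ and $K$ can be absorbed in such a bound. Two sequences $(\xi_i)_{i\le N}$ and $(\xi_i')_{i\le N}$ are \emph{$K$-close} if they have a coupling under which the event $\{\max_{k}|\sum_{i\le k}(\xi_i-\xi_i')|>CK\}$ is negligible. By gluing couplings, this relation is transitive up to a change of constants.

\begin{theorem}\label{theo:blocks}
Let $\xi_i=Z_i+R_i$, $1\le i\le N$, where the pairs $(Z_i,R_i)$ are independent, $Z_i\in\mathcal Z(K,c_0)$ and $|R_i|\le c_0$. Under (\ref{eq:K}), the sequence $(\xi_i)$ is $K$-close to a sequence of independent Gaussian vectors with the same means and covariance matrices.
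\end{theorem}

The dependence between $Z_i$ and $R_i$ is arbitrary. After subtracting $\E[R_i]$, we assume in the proof that $\E[\xi_i]=0$ and $|R_i|\le2c_0$. We drop the index $i$ when dealing with one summand.

\subsection{Smoothing}

For real $h$, let $\pr_h$ be the probability with density $e^{h\cdot Z-\Lambda(h)}$ with respect to $\pr$. By Cauchy's estimates, each derivative of $\Lambda$ is $O(K)$ on $\{|z|\le1/(2c_0)\}$. We can thus fix $\delta>0$ such that, for real $h,t$ with $|h|,|t|\le\delta$,
\begin{gather}
\nabla^2\Lambda(h)=\cov(Z)+O(K|h|)\;,\qquad cK\,\Id\le\nabla^2\Lambda(h)\le CK\,\Id\;,\label{eq:hess}\\
\E_h[e^{\mathrm i t\cdot(Z-\nabla\Lambda(h))}]=\exp\{-\tfrac12t^\top\nabla^2\Lambda(h)t+O(K|t|^3)\}\;,\label{eq:cf}
\end{gather}
and the remainder in (\ref{eq:cf}) is at most half of the quadratic term in modulus. If $|x|\le c_1K$ with $c_1$ small, then $h\cdot x-\Lambda(h)$ is negative for $|h|=\delta$ and vanishes at $0$. It has an interior maximum, so $x=\nabla\Lambda(h)$ for some $|h|<\delta$.

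\begin{lemma}\label{lem:local}
There is a constant $a>0$ such that, for $|h|\le\delta$, we have $\pr_h(|Z-x|<a)\le CK^{-d/2}$ for all $x$, and $\pr_h(|Z-x|<a)\ge cK^{-d/2}$ if $|x-\nabla\Lambda(h)|\le\sqrt K$.
\end{lemma}

\begin{proof}
Let $n_h$ be the Gaussian density with mean $\nabla\Lambda(h)$ and covariance $\nabla^2\Lambda(h)$. If $\kappa$ is a fixed Schwartz function whose Fourier transform is supported in $\{|t|\le\delta\}$, then Fourier inversion and (\ref{eq:cf}) give, uniformly in $x$,
\[
\Big|\E_h[\kappa(Z-x)]-n_h(x)\int\kappa\Big|\le C\int(|t|+K|t|^3)e^{-cK|t|^2}\rmd t\le CK^{-(d+1)/2}\;.
\]
Choose such a function with $0\le\kappa\le1$ and $\kappa(0)>0$. This gives the upper bound for balls of a small fixed radius, hence of any fixed radius. The function $(1-|y|^2/a^2)\kappa(y)$ satisfies the same support condition, is at most $\mathbf 1\{|y|<a\}$, and has a positive integral if $a$ is large. This gives the lower bound.
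\end{proof}

Partition $\R^d$ into cubes $Q$ of side $4(a+c_0+1)$ and centers $x_Q$, and discard those with $\pr(Z\in Q)=0$. Call $Q$ \emph{central} if $|x_Q|\le c_1K$. Set
\[
b_Q=\E[\xi\mid Z\in Q]\;,\qquad \Gamma_Q=\cov(\xi\mid Z\in Q)+\mathbf 1\{Q\text{ is not central}\}\,\Id\;.
\]
With $\zeta$ an independent standard Gaussian vector, define
\[
\tilde\xi=b_Q+\Gamma_Q^{1/2}\zeta\quad\text{on }\{Z\in Q\}\;.
\]
Then $\E[\tilde\xi]=0$ and $\cov(\tilde\xi)=\cov(\xi)+p_0\Id$, where $p_0$ is the probability that the cube containing $Z$ is not central. By (\ref{eq:hess}) and Chernoff's bound, $p_0\le e^{-cK}$.

\begin{lemma}\label{lem:smooth}
For every cube, $c\,\Id\le\Gamma_Q\le C\,\Id$. The sequence $(\xi_i)$ is $K$-close to the sequence of independent vectors $(\tilde\xi_i)$.
\end{lemma}

\begin{proof}
Given $Z\in Q$ we have $|\xi-b_Q|\le C$, so only the lower bound for central cubes needs a proof. Choose $h$ with $\nabla\Lambda(h)=x_Q$. For a unit vector $u$, the two balls of radius $a$ centered at $x_Q\pm(a+2c_0+1)u$ lie in $Q$. By Lemma~\ref{lem:local}, each has probability at least $c$ under $\pr_h(Z\in\cdot\mid Z\in Q)$. The same holds under $\pr$, because $e^{h\cdot x}$ varies by a bounded factor on $Q$. On the first ball $u\cdot(\xi-x_Q)\ge1$, and on the second $u\cdot(\xi-x_Q)\le-1$. Hence $u^\top\Gamma_Qu\ge c$.

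Now condition on the cubes $Q_i\ni Z_i$. Outside a negligible event they are all central. The vectors $\xi_i-b_{Q_i}$ are then independent, centered and bounded by $C$, with covariances $\Gamma_{Q_i}\ge c\,\Id$. Theorem~\ref{theo:zaitsev} shows that they are $K$-close to independent Gaussian vectors with covariances $\Gamma_{Q_i}$, which is the claim.
\end{proof}

The vector $\tilde\xi$ need not belong to $\mathcal Z(K,C)$. The next lemma records the properties which survive the smoothing.

\begin{lemma}\label{lem:tilt}
There is a constant $\delta_1\in(0,\delta]$ with the following property. Let $|h|\le\delta_1$ and $\eta=|h|+K^{-1/2}$. Under the law of $\tilde\xi$ tilted by $e^{h\cdot x}$,
\begin{enumerate}[(i)]
\item the covariance is $\cov(\tilde\xi)+O(K|h|)$ and lies between $cK\,\Id$ and $CK\,\Id$;
\item the centered moments of orders three and four are $O(K^{3/2}\eta)$ and $O(K^2)$;
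\item the density is at most $CK^{-d/2}$ and its Fisher information is at most $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\tilde R=\tilde\xi-Z$, so that $|\tilde R|\le C(1+|\zeta|)$. The tilted probability has density $w=e^{h\cdot\tilde R}/\E_h[e^{h\cdot\tilde R}]$ with respect to $\pr_h$. Let $U=Z-\nabla\Lambda(h)$. For each fixed $p$, the norms of $w-1$, $\tilde R$ and $U$ in $L^p(\pr_h)$ are $O(|h|)$, $O(1)$ and $O(\sqrt K)$. By H\"older's inequality,
\[
\E_h[w\,(U+\tilde R)^{\otimes p}]=\E_h[U^{\otimes p}]+O(K^{p/2}\eta)\;,\qquad1\le p\le4\;.
\]
Since $\E_h[U]=0$ and $\E_h[U^{\otimes3}]=O(K)$, this proves (ii). With (\ref{eq:hess}) it also shows that the tilted covariance is $\cov(Z)+O(K\eta)$. This gives the two-sided bound in (i) if $\delta_1$ is small, and the first statement of (i) when $|h|\ge K^{-1/2}$. When $|h|\le K^{-1/2}$, the derivative in $h$ of the tilted covariance is the third centered moment, which is $O(K)$ by (ii). Integrating completes the proof of (i).

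As $\E_h[e^{h\cdot\tilde R}]\ge c$, the tilted density at $x$ is at most $C\sum_Q\pr_h(Z\in Q)e^{-c|x-x_Q|^2}$, which is $O(K^{-d/2})$ by Lemma~\ref{lem:local}. Finally, the tilted law is a mixture of Gaussian laws with covariances $\Gamma_Q\ge c\,\Id$, and the Fisher information is convex.
\end{proof}

\subsection{Densities and scores of the sums}

For a set $I$ of $\ell$ indices, let $\tilde S_I=\sum_{i\in I}\tilde\xi_i$, $\Gamma_I=\cov(\tilde S_I)$ and $v_I=\ell K$. The density $p_I$ of $\tilde S_I$ is a mixture $\sum_kw_kn_k$ of Gaussian densities with covariances between $c\ell\,\Id$ and $C\ell\,\Id$. It is therefore smooth and positive, with Fisher information at most $C$.

Its score $\nabla\log p_I$ grows at most linearly. Indeed, let $b_k$ be the mean of $n_k$. For some $M=M(\ell)$ we have $n_k(x)\le Me^{-|x-b_k|^2/M}$ and $|\nabla\log n_k(x)|\le M|x-b_k|$. Jensen's inequality with the weights $w_kn_k(x)/p_I(x)$ gives $|\nabla\log p_I(x)|^2\le M^3\log(M/p_I(x))$, and $p_I$ is bounded below by any one of its terms.

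We measure the distance to the Gaussian law by
\[
\Delta_I(x)=\Gamma_I\nabla\log p_I(x)+x\;.
\]
The bound on the Fisher information yields $\|\Delta_I(\tilde S_I)\|_2\le Cv_I$.

\begin{lemma}\label{lem:score}
There are constants $\ell_0$ and $c_2>0$ such that, for $\ell\ge\ell_0$, $v=v_I$ and $|x|\le c_2v$,
\begin{gather}
cv^{-d/2}e^{-C|x|^2/v}\le p_I(x)\le Cv^{-d/2}e^{-c|x|^2/v}\;,\label{eq:density}\\
|\Delta_I(x)|\le C\big(1+K\ell^{-1/2}+|x|^2/v\big)\;.\label{eq:score}
\end{gather}
Moreover $\pr(|\tilde S_I|>c_2v)\le Ce^{-cv}$.
\end{lemma}

\begin{proof}
Let $\Lambda_I(h)=\log\E[e^{h\cdot\tilde S_I}]$. By Lemma~\ref{lem:tilt}(i), on $\{|h|\le\delta_1\}$ its Hessian is $\Gamma_I+O(v|h|)$ and lies between $cv\,\Id$ and $Cv\,\Id$. The last statement follows from Chernoff's bound. If $c_2$ is small, there is, as before, $|h|<\delta_1$ with $\nabla\Lambda_I(h)=x$, and
\begin{align}\label{eq:saddle}
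|h|\asymp|x|/v\;,\qquad h\cdot x-\Lambda_I(h)\asymp|x|^2/v\;,\qquad x-\Gamma_Ih=O(|x|^2/v)\;.
\end{align}
The tilted density $q(y)=e^{h\cdot y-\Lambda_I(h)}p_I(y)$ has mean $x$. Let $f_i$ be the characteristic function of the tilted law of $\tilde\xi_i$, centered and divided by $\sqrt K$, and let $f=\prod_{i\in I}f_i$. Then
\[
q(x)=\frac{K^{-d/2}}{(2\pi)^d}\int f(t)\,\rmd t\;,\qquad|\nabla q(x)|=\frac{K^{-(d+1)/2}}{(2\pi)^d}\Big|\int tf(t)\,\rmd t\Big|\;.
\]
By Lemma~\ref{lem:tilt}(i), (ii) and Taylor's formula, there is a constant $t_0>0$ such that
\[
\big|f(t)-e^{-t^\top\nabla^2\Lambda_I(h)t/(2K)}\big|\le C\ell(\eta|t|^3+|t|^4)e^{-c\ell|t|^2}\;,\qquad|t|\le t_0\;.
\]

For $|t|\ge t_0$ we have $|f_i(t)|\le e^{-c}$. Indeed, the rescaled law has density at most $C$ and gives mass at least $1/2$ to a ball of fixed radius. Uniformly in $\alpha\in\R$ and $|t|\ge t_0$, the part of this ball where $\cos(t\cdot y-\alpha)>1-s$ has volume $O(\sqrt s)$, hence mass at most $1/4$ if $s$ is a small constant. Next, Plancherel's identity and Lemma~\ref{lem:tilt}(iii) give $\int|f_i|^2\le C$ and $\int|t|^2|f_i|^2\le CK$. Applying the Cauchy--Schwarz inequality to two of the factors, we get
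\[
\int_{|t|>t_0}|f|\le Ce^{-c\ell}\;,\qquad\int_{|t|>t_0}|t||f|\le C\sqrt Ke^{-c\ell}\;.
\]

The Gaussian term contributes a quantity of order $\ell^{-d/2}$ to $\int f$, and the errors are $O(\ell^{-(d+1)/2})$. Thus $q(x)\asymp v^{-d/2}$ for $\ell\ge\ell_0$, and (\ref{eq:density}) follows from (\ref{eq:saddle}). By symmetry, the Gaussian term contributes nothing to $\int tf$. Therefore
\[
v\,\frac{|\nabla q(x)|}{q(x)}\le C\big(\sqrt K\eta+\sqrt{K/\ell}+K\ell^{1+d/2}e^{-c\ell}\big)\le C\big(1+v|h|^2+K\ell^{-1/2}\big)\;.
\]
Since $\Delta_I(x)=\Gamma_I\nabla\log q(x)+x-\Gamma_Ih$, this and (\ref{eq:saddle}) prove (\ref{eq:score}).
\end{proof}

\subsection{Proof of Theorem~\ref{theo:blocks}}

By Lemma~\ref{lem:smooth} and the bound on $p_0$, it is enough to show that $(\tilde\xi_i)$ is $K$-close to independent centered Gaussian vectors with covariances $\cov(\tilde\xi_i)$. Adding independent copies of $\tilde\xi_1$, we may assume that $N=\ell_02^J$, where $J\le CK$. Halve $I_*=\{1,\dots,N\}$ repeatedly until the intervals have length $\ell_0$, and call the last ones leaves. Outside a negligible event all the summands, Gaussian or not, have norm at most $K$. Hence only the partial sums at the ends of the leaves need to be compared.

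\paragraph{Construction.} We generate the vectors $\tilde S_I$ and Gaussian vectors $G_I$ from the root down. Lemma~\ref{lem:langevin} with $p=p_{I_*}$, $W=\Gamma_{I_*}$ and $b=0$ gives $\tilde S_{I_*}=G_{I_*}+e_*$.

Suppose that $\tilde S_I=s$ has been generated and that $I$ has left and right halves $I'$ and $I''$. Apply Lemma~\ref{lem:langevin} to the density proportional to $p_{I'}(y)p_{I''}(s-y)$, with
\[
W=W_I=(\Gamma_{I'}^{-1}+\Gamma_{I''}^{-1})^{-1}\;,\qquad b=\Gamma_{I'}\Gamma_I^{-1}s=W_I\Gamma_{I''}^{-1}s\;.
\]
The function $H$ of that lemma is then
\[
H(y)=W_I\Gamma_{I'}^{-1}\Delta_{I'}(y)-W_I\Gamma_{I''}^{-1}\Delta_{I''}(s-y)\;,
\]
where both matrices have norm at most $C$. We obtain
\[
\tilde S_{I'}=\Gamma_{I'}\Gamma_I^{-1}\tilde S_I+\zeta_I+e_I\;,\qquad e_I=\int_{-\infty}^0e^tH(U_t)\,\rmd t\;,
\]
with $\zeta_I\sim N(0,W_I)$, and we set $\tilde S_{I''}=\tilde S_I-\tilde S_{I'}$. These steps are performed independently for the intervals of one generation, given the $\sigma$-field $\mathcal F_I$ of all earlier steps.

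The vectors $\tilde S_I$ then have the right joint law. The $\zeta_I$ are independent, and independent of $G_{I_*}$, because their conditional laws are deterministic. Put $G_{I'}=\Gamma_{I'}\Gamma_I^{-1}G_I+\zeta_I$ and $G_{I''}=G_I-G_{I'}$. By the formula for Gaussian conditional laws, the $G_I$ are the sums over $I$ of independent Gaussian vectors with the required covariances.

The differences $d_I=\tilde S_I-G_I$ satisfy
\[
\Gamma_{I'}^{-1}d_{I'}=\Gamma_I^{-1}d_I+\Gamma_{I'}^{-1}e_I\;,\qquad\Gamma_{I''}^{-1}d_{I''}=\Gamma_I^{-1}d_I-\Gamma_{I''}^{-1}e_I\;.
\]
Let $k$ be the right end of a leaf $I_0$, with ancestors $I_1\subset\dots\subset I_J=I_*$. In the sum of the differences over the leaves contained in $[1,k]$, the coefficient of $e_I$ is $\Gamma_{I'\cap[1,k]}\Gamma_{I'}^{-1}-\Gamma_{I''\cap[1,k]}\Gamma_{I''}^{-1}$. It is bounded, and vanishes unless $k\in I$. So the error at $k$ is at most
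\begin{align}\label{eq:branch}
C\Big(|e_*|+\sum_{j=1}^J|e_{I_j}|\Big)\;.
\end{align}

\paragraph{Bound along a branch.} Call $y$ regular if $|y|\le c_2v_{I'}$ and $|s-y|\le c_2v_{I''}$. Write $e_I=e_I^{(1)}+e_I^{(2)}$, where $e_I^{(1)}$ is the integral over the times $t$ at which $U_t$ is regular. Each pair $(\tilde S_I,U_t)$ has the law of $(\tilde S_I,\tilde S_{I'})$. By the Cauchy--Schwarz inequality and Lemma~\ref{lem:score}, $\E|e_I^{(2)}|\le Cv_Ie^{-cv_I}$. Hence $\sum_I|e_I^{(2)}|\le1$ outside a negligible event.

Set $y_I=v_I^{-1}|\tilde S_I|^2\,\mathbf 1\{|\tilde S_I|\le c_2v_I\}$. Regular points exist only if $|s|\le c_2v_I$. We may thus use the lower bound in (\ref{eq:density}) for $I$ and the upper bound for $I'$ and $I''$. For a small constant $c_3$, this yields
\[
\E[e^{c_3y_I}]\le C\;,\qquad\E\big[e^{c_3(y_{I'}+y_{I''})}\mathbf 1\{\tilde S_{I'}\text{ regular}\}\mid\tilde S_I\big]\le Ce^{Cy_I}\;.
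\]
By (\ref{eq:score}) and Jensen's inequality for the measure $e^t\rmd t$, there is a constant $\lambda>0$ such that
\[
\E\big[e^{\lambda|e_I^{(1)}|}\mid\mathcal F_I\big]\le\exp\{C(1+K|I|^{-1/2}+y_I)\}\;.
\]
The same two estimates, without conditioning, show that $|e_*|\le CK$ outside a negligible event. Conditioning successively from the root to $I_0$, we find that
\[
\E\Big[\exp\sum_{j=1}^J\big\{\lambda|e^{(1)}_{I_j}|-C(1+K|I_j|^{-1/2}+y_{I_j})\big\}\Big]\le1\;.
\]
Since $J\le CK$ and $\sum_j|I_j|^{-1/2}\le C$, Markov's inequality shows that (\ref{eq:branch}) is at most $C(K+\sum_jy_{I_j})$ outside a negligible event.

Finally, let $F_0=I_0$ and $F_j=I_j\setminus I_{j-1}$. We have $|\tilde S_{I_j}|/\sqrt{v_{I_j}}\le\sum_{i\le j}2^{(i-j)/2}|\tilde S_{F_i}|/\sqrt{v_{F_i}}$, so Young's convolution inequality gives $\sum_jy_{I_j}\le C\sum_j|\tilde S_{F_j}|^2/v_{F_j}$. Outside a negligible event the last sum equals $\sum_jy_{F_j}$. These $J+1$ terms are independent and $\E[e^{c_3y_{F_j}}]\le C$, so their sum is at most $CK$ outside a negligible event. A union bound over the leaves ends the proof.\qed

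\section{Proof of Theorem~\ref{theo:shift}}\label{sec:shift}

Constants may now depend on $\varphi$ and on the law of $\varepsilon_0$.

\subsection{Reduction to martingale differences}

We use the decomposition of \cite{gordin}. By (\ref{eq:holder}) with $r=0$, we have $\varphi(x)=u(x_0)+O(1)$ for a function $u$ such that $|u(\varepsilon_0)|$ has an exponential moment. Let $\mathsf E_j$ denote integration with respect to the coordinates of index larger than $j$. For $i\ne j$, (\ref{eq:holder}) gives $|(\mathsf E_j-\mathsf E_{j-1})X_i|\le C\theta^{|i-j|}$ everywhere. Define
\[
D_j=\sum_{i\in\Z}(\mathsf E_j-\mathsf E_{j-1})X_i=\psi(\varepsilon_j,\varepsilon_{j-1},\dots)\;.
\]
Since $X_i=\sum_j(\mathsf E_j-\mathsf E_{j-1})X_i$, the difference $S_n-\sum_{j=1}^nD_j$ involves only pairs $(i,j)$ with exactly one index in $[1,n]$. It is thus bounded by $C$, and $\Sigma=\cov(D_0)$. The vectors $D_j$ lie a.s.\ in the range of $\Sigma$. There is nothing to prove if $\Sigma=0$. Otherwise, after a projection and a linear change of coordinates, we may assume that $\Sigma=\Id$.

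For every $x$ we have $\E[\psi(\varepsilon_0,x)]=0$ and $|\psi(a,x)|\le|u(a)|+C$. If the first $r+1$ arguments of $\psi$ are fixed, its oscillation is at most $C\theta^{r/2}$: in the series defining $D_0$, use (\ref{eq:holder}) for $|i|\le r/2$ and the bound $C\theta^{|i|}$ for the other terms. Put $\vartheta=\sqrt\theta$. Fix a one-sided sequence $x^*$ and define, for $k\le j$,
\[
D_j^k=\psi(\varepsilon_j,\dots,\varepsilon_k,x^*)\;.
\]
These are again martingale differences, and $|D_j-D_j^k|\le C\vartheta^{j-k}$.

\begin{lemma}\label{lem:cumulants}
There is $c_0$ such that $Z=\sum_{j=1}^KD_j^1$ belongs to $\mathcal Z(K,c_0)$ for all large $K$.
\end{lemma}

\begin{proof}
By orthogonality, $\cov(Z)=K\,\Id+O(1)$. For the Laplace transform we use Nagaev's spectral method. For a function $F$ of one-sided sequences, let $\mathrm{osc}_r(F)$ be its largest oscillation when the first $r$ coordinates are fixed. The bounded measurable functions with finite norm $\|F\|=\sup|F|+\sup_{r\ge0}\vartheta^{-r}\mathrm{osc}_r(F)$ form a Banach algebra. On it, define
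\[
\mathcal L_zF(x)=\E[e^{z\cdot\psi(\varepsilon_0,x)}F(\varepsilon_0,x)]\;.
\]
As $\|\psi(a,\cdot)\|\le|u(a)|+C$, the power series of $z\mapsto\mathcal L_z$ converges in operator norm near $0$. Also $\mathrm{osc}_r(\mathcal L_0F)\le\mathrm{osc}_{r+1}(F)$, so $\mathcal L_0^k$ converges geometrically, in operator norm, to the projection which maps $F$ to its mean under the product law.

By analytic perturbation of a simple isolated eigenvalue \cite[Chapter VII]{kato}, we have $\mathcal L_z^K=\lambda(z)^K\Pi_z+O(\kappa^K)$ near $0$, where $\kappa<1$, $\lambda$ and $\Pi$ are analytic, $\lambda(0)=1$ and $\Pi_01=1$. Since $\E[e^{z\cdot Z}]=\mathcal L_z^K1(x^*)$, we get $|\lambda(z)^{-K}\E[e^{z\cdot Z}]-1|\le1/2$ on a fixed ball for all large $K$. Taking logarithms gives the result.
\end{proof}

\subsection{Proof of (\ref{eq:finite})}

Let $K\ge C\log n$ be an even integer, with $C$ large. Cut the innovations into groups $\omega_i=(\varepsilon_{k_i},\dots,\varepsilon_{iK})$, where $k_i=(i-1)K+1$. Only $O(n)$ groups will be used. Set
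\[
Z_i=\sum_{j=k_i}^{iK}D_j^{k_i}\;,\qquad L_i=\sum_{j=k_i}^{k_i+K/2-1}\big(D_j^{k_i-K/2}-D_j^{k_i}\big)\;.
\]
The vector $Z_i$ is a function of $\omega_i$ with the law of $Z$. The link $L_i$ depends only on the second half of $\omega_{i-1}$ and the first half of $\omega_i$. Moreover,
\begin{align}\label{eq:groups}
|L_i|\le C\;,\qquad\Big|\sum_{j=k_i}^{iK}D_j-Z_i-L_i\Big|\le C\vartheta^{K/2}\;.
\end{align}

\paragraph{The odd groups.} Condition on the groups of even index. The vectors $\xi_i=Z_i+L_i+L_{i+1}$, $i$ odd, are then independent. They satisfy the assumptions of Theorem~\ref{theo:blocks}, with constants which do not depend on the conditioning. As $Z_i$ and $L_i$ have conditional mean zero, the conditional mean of $\xi_i$ is a bounded function $b(\omega_{i+1})$. The links $L_i$ and $L_{i+1}$ are conditionally independent, so the conditional covariance of $\xi_i$ has the form
\[
\cov(Z)+M^-(\omega_{i-1})+M^+(\omega_{i+1})\;.
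\]
Here $M^-=\cov(L_i)+\cov(L_i,Z_i)+\cov(Z_i,L_i)$, computed conditionally, and $M^+$ is the same expression with $L_{i+1}$.

The matrices $M^\pm$ are bounded uniformly in $K$. To see this, resample one innovation $\varepsilon_t$ of $\omega_i$. This changes $Z_i$ by $O(1)$ in $L^2$, $L_i$ by at most $C\vartheta^{t-k_i}$ and $L_{i+1}$ by at most $C\vartheta^{iK-t}$. By the martingale decomposition along the coordinates, a covariance is bounded by the sum over $t$ of the products of these quantities, which is $O(1)$.

By Theorem~\ref{theo:blocks}, we may replace $\xi_i$ by $b(\omega_{i+1})+G_i^-+G_i^+$, with an error at most $CK$ in all partial sums outside a negligible event. Here, given the even groups, the $G_i^\pm$ are independent centered Gaussian vectors with covariances $\frac12\cov(Z)+M^\pm(\omega_{i\pm1})$. These matrices are positive definite for large $K$.

\paragraph{The even groups.} For $i$ even, put
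\[
\xi_i'=Z_i+b(\omega_i)+G_{i-1}^++G_{i+1}^-\;.
\]
Outside a negligible event $|G_i^\pm|\le K$ for all $i$, and then $\sum_{i\le2k}(Z_i+L_i)=\xi_2'+\xi_4'+\dots+\xi_{2k}'+O(K)$ uniformly in $k$. The vectors $\xi_i'$ are i.i.d., with the law of
\[
Z_2+b(\omega_2)+\{\cov(Z)+M^-(\omega_2)+M^+(\omega_2)\}^{1/2}\zeta\;,
\]
where $\zeta$ is an independent standard Gaussian vector. They are centered. By the law of total covariance and (\ref{eq:groups}),
\[
\cov(\xi_2')=\cov(\xi_1+Z_2)=2K\,\Id+O(e^{-cK})\;.
\]

Write the vector above as $Z'+R'$ with $Z'=Z_2+\cov(Z)^{1/2}\zeta\in\mathcal Z(K,C)$. The square root is $CK^{-1/2}$-Lipschitz on matrices larger than $cK\,\Id$, so $|R'|\le C(1+|\zeta|/\sqrt K)$. Replace $R'$ by $0$ on the negligible event $\{|\zeta|>\sqrt K\}$. This changes the mean and covariance by $O(e^{-cK})$ and allows a second application of Theorem~\ref{theo:blocks}. Errors of order $e^{-cK}$ in the Gaussian means and covariances are absorbed by (\ref{eq:K}). We conclude that the sums of the $D_j$ over consecutive intervals of length $2K$ are $K$-close to i.i.d.\ $N(0,2K\,\Id)$ vectors.

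Interpolate the latter by a Brownian motion. Outside a negligible event, on each of these intervals its oscillation is at most $K$ and $\sum_j|D_j|\le\sum_j(|u(\varepsilon_j)|+C)\le CK$. Taking $K$ proportional to $x$ proves (\ref{eq:finite}).

\subsection{The almost sure statement}

Let $n_l=2^{2^l}$. The sequences $\{D_j^{n_l+1},\,n_l<j\le n_{l+1}\}$, $l\ge0$, are independent, and the partial sums of each differ by at most $C$ from the corresponding sums of the $D_j$. Apply (\ref{eq:finite}) to each of them with $x=C2^l$, using independent randomizations, and concatenate the Brownian paths. By the Borel--Cantelli lemma, the error on the $l$-th interval is a.s.\ $O(2^l)$. For $n_l<n\le n_{l+1}$ the total error is $O(\sum_{i\le l}2^i)=O(\log n)$.\qed

\section{Proof of Theorem~\ref{theo:main}}\label{sec:markov}

\subsection{Regeneration of the chain}

We may assume that $\epsilon\le1/2$, and we realize $\{Y_j,j\ge0\}$ by the splitting method of \cite{an} and \cite{nummelin}. A trial starts at the first time $t$ such that $Y_t\in A$. It succeeds with probability $\epsilon$, in which case $Y_{t+m}$ is drawn from $\nu$. Otherwise $Y_{t+m}$ is drawn from $(P^m(Y_t,\cdot)-\epsilon\nu)/(1-\epsilon)$. The intermediate states are drawn from their conditional law given $(Y_t,Y_{t+m})$, as a function of this pair and of a new uniform variable. The next trial starts at the first visit to $A$ at or after time $t+m$.

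Let $t_0<t_1<\cdots$ be the times at which successful trials end. The $k$-th cycle is the path on $[t_k,t_{k+1})$, and $\tau_k$ is its length. The $k$-th \emph{letter} consists of the path on $[t_k,t_{k+1}-m]$ and of the uniform variable used in the last trial of the cycle. The letters are i.i.d. Each contains a visit to $A$ and determines the length of its cycle. The whole $k$-th cycle is a function of the letters $k$ and $k+1$.

By (\ref{eq:drift}), the hitting time $\sigma_A\ge0$ of $A$ satisfies $\E_y[\gamma^{-\sigma_A}]\le V(y)$. Since $P^mV$ is bounded on $A$, the integrals of $V$ under $\nu$ and under the residual kernels are uniformly bounded. Within a cycle, the waiting times for the successive trials thus have a uniformly bounded conditional exponential moment, whatever the outcomes of the trials. The number of trials is geometric. Hence $t_0<\infty$ a.s.\ and $\tau_0$ has an exponential moment.

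Every two-sided sequence of letters determines a trajectory. Let $\Phi_k$ be the sum of the values of $g$ along its $k$-th cycle. Then $|\Phi_k|\le C\tau_k$ and, by Assumption~\ref{hypo:drift}(iv), for all $r\ge0$,
\begin{align}\label{eq:weighted}
\text{changing the letters outside }[k-r,k+r]\text{ changes }\Phi_k\text{ by at most }C\tau_k\theta^r\;.
\end{align}
This is (\ref{eq:holder}) except for the unbounded factor $\tau_k$, which we now remove.

\subsection{A second regeneration}

The construction is similar to the one used by \cite{cff} for chains with long memory. For $M\ge1$, let $\rho_k=\min\{r\ge0:\tau_k\theta^{r/2}\le M\}$. Then $\rho_k\le C(1+\log\tau_k)$, and $\rho_k\to0$ as $M\to\infty$. By dominated convergence we can fix $M$ and $t>0$ such that
\begin{align}\label{eq:two}
\E[e^{t\tau_0+2\rho_0}]\le2\;.
\end{align}
Attach to the letter $k$ the interval $[k-\rho_k,k+\rho_k]$. Say that $l\ge1$ is a \emph{cut} if none of these intervals contains both $l-1$ and $l$. For a two-sided i.i.d.\ sequence of letters this event has probability $\prod_{i\ge0}\pr(\rho_0\le i)^2$, which is positive by (\ref{eq:two}). By the ergodic theorem there are a.s.\ infinitely many cuts $l_0<l_1<\cdots$. Let $\varepsilon_i$ be the word formed by the letters with indices in $[l_{i-1},l_i)$, and let $T_i$ be the sum of their lengths $\tau_k$.

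Call a word \emph{prime} if all its intervals stay inside it and every pair of its consecutive positions is contained in one of them.

\begin{lemma}
The words $\varepsilon_i$, $i\ge1$, are i.i.d.\ and prime, and $\E[e^{tT_1}]<\infty$.
\end{lemma}

\begin{proof}
Fix values of $l_0<\dots<l_q$. The event that these are the first cuts is the intersection of three events: one which depends only on the letters before $l_0$; the event that the $q$ words are prime; and $\{\rho_k\le k-l_q\text{ for all }k\ge l_q\}$. They are independent, and the probability of the third does not depend on $l_q$. So the law of the first $q$ words is $c\,\pi^{\otimes q}$, where $c$ does not depend on $q$ and $\pi$ is the sum over $p\geq1$ of the laws of $p$ i.i.d.\ letters, restricted to prime words. The total mass is $1$ for every $q$, hence $\pi$ is a probability and $c=1$.

In a prime word with $p$ letters, $2\sum\rho_k\ge p-1$. By (\ref{eq:two}), $\E[e^{tT_1}]\le\sum_{p\ge1}e^{1-p}2^p<\infty$.
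\end{proof}

Extend $\{\varepsilon_i\}$ to a two-sided i.i.d.\ sequence. It determines a trajectory which coincides with that of the chain from the start of $\varepsilon_1$ on. Let $\Psi_i$ be the sum of the $\Phi_k$ over the word $\varepsilon_i$, computed along this new trajectory. Then $|\Psi_i|\le CT_i$.

Consider two sequences of prime words which agree at the indices $|i|\le r$, and let the word of index $0$ occupy the positions $[l,l']$. For $k\in[l,l']$, put $s_k=\min(k-l,l'-k)$. Since the word is prime, $s_k\ge\rho_k$ and so $\tau_k\theta^{s_k/2}\le M$. By (\ref{eq:weighted}), the two values of $\Psi_0$ differ by at most
\[
C\sum_{k=l}^{l'}\tau_k\theta^{r+s_k}\le CM\theta^r\sum_{k=l}^{l'}\theta^{s_k/2}\le C\theta^r\;.
\]
Thus $(\Psi_0,T_0)$ satisfies (\ref{eq:holder}) as a function of the words.

\subsection{Change of time}

Let $N(u)=\max\{k:T_1+\dots+T_k\le u\}$ and $\bar\tau=\E[T_1]$. By Assumption~\ref{hypo:drift}(iv), the modification of the past changes the partial sums by at most $C\sum_{i\ge1}T_i\theta^i<\infty$. Since $g$ is bounded and $\max_{i\le n}T_i=O(\log n)$, we have a.s.
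\begin{align}\label{eq:cycles}
S_n=\sum_{i=1}^{N(n)}\Psi_i+O(\log n)\;.
\end{align}
In particular $S_n/n\to\E[\Psi_0]/\bar\tau$ a.s., and bounded convergence gives $\E[\Psi_0]=0$. Theorem~\ref{theo:shift} in dimension $d+1$ yields a Brownian motion $(B_1,B_2)$ in $\R^d\times\R$ such that a.s.
\[
\sum_{i=1}^k\Psi_i=B_1(k)+O(\log k)\;,\qquad\sum_{i=1}^kT_i=\bar\tau k+B_2(k)+O(\log k)\;.
\]
We will use the standard fact that a.s., for any Brownian motion $B$ and as $u\to\infty$,
\begin{align}\label{eq:modulus}
|B(t)-B(t')|=O\big(\sqrt{(1+|t-t'|)\log u}\big)\quad\text{uniformly in }t,t'\le u\;.
\end{align}
Let $s^2$ be the variance of $T_1$. If $s=0$, the theorem follows from (\ref{eq:cycles}) with $B(u)=B_1(u/\bar\tau)$.

If $s>0$, we argue as in \cite{mr}. Write $B_1=\beta B_2+B_3$, with $\beta\in\R^d$ and $B_3$ independent of $B_2$. Put $\alpha=\bar\tau^2/s^2$. The increments of $l\mapsto\bar\tau l/\alpha+B_2(l/\alpha)$ have the mean and variance of an exponential variable with mean $s^2/\bar\tau$. By the i.i.d.\ case of Theorem~\ref{theo:shift}, we can construct from $B_2$ and an independent randomization a Poisson process $\mathcal P$ whose $l$-th point is $\bar\tau l/\alpha+B_2(l/\alpha)+O(\log l)$. It is independent of $B_3$.

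Let $N'(u)=\mathcal P(u)/\alpha$. Both $t=N(u)$ and $t=N'(u)$ are $O(u)$ and satisfy $\bar\tau t+B_2(t)=u+O(\log u)$. By (\ref{eq:modulus}), $N(u)-N'(u)=O(\log u)$. Using (\ref{eq:cycles}) and (\ref{eq:modulus}) again,
\[
S_n=B_1(N'(n))+O(\log n)=\beta\{n-\bar\tau N'(n)\}+B_3(N'(n))+O(\log n)\;.
\]
The main term is a centered L\'evy process with exponential moments. A last application of the i.i.d.\ case of Theorem~\ref{theo:shift} to its increments concludes the proof.\qed

\appendix
\section{Couplings}

A coupling of two laws on Polish spaces can be realized on an extension of any probability space which carries one of them. In Section~\ref{sec:shift} we couple conditional laws, and the coupling must depend measurably on the conditioning. If $\Delta$ denotes the maximal difference of the partial sums, it suffices to take an optimal coupling for the continuous cost $\min(1,(\Delta-CK)_+)$. Such a coupling can be selected measurably by \cite[Corollary~5.22]{villani}.

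The following statement is the case of bounded vectors of the main theorem of \cite{zaitsev01}; see also \cite{zaitsev02}. For $d=1$ it is due to \cite{sakhanenko}.

\begin{theorem}\label{theo:zaitsev}
Let $\xi_1,\dots,\xi_N$ be independent centered vectors in $\R^d$ such that $|\xi_i|\le M$ and $\cov(\xi_i)\ge M^{-1}\Id$. They can be coupled with independent centered Gaussian vectors $G_i$ with the same covariances in such a way that
\[
\E\Big[\exp\Big(c\max_{k\le N}\Big|\sum_{i\le k}(\xi_i-G_i)\Big|\Big)\Big]\le(2N)^C\;,
\]
where $c,C>0$ depend only on $d$ and $M$.
\end{theorem}

The last tool is the classical synchronous coupling of a Langevin diffusion with an Ornstein--Uhlenbeck process.

\begin{lemma}\label{lem:langevin}
Let $p$ be a smooth positive probability density on $\R^d$ with a finite mean, such that $\nabla\log p$ grows at most linearly. Let $b\in\R^d$, let $W$ be positive definite and set $H(y)=W\nabla\log p(y)+y-b$. There are a continuous process $\{U_t,t\le0\}$, whose marginals all have density $p$, and a vector $G\sim N(0,W)$ such that
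\[
U_0=b+G+\int_{-\infty}^0e^tH(U_t)\,\rmd t\;.
\]
If $p$ and $b$ depend measurably on a parameter, so does the law of $(U,G)$.
\end{lemma}

\begin{proof}
Let $B$ be a standard Brownian motion. The equation $\rmd U_t=W\nabla\log p(U_t)\rmd t+(2W)^{1/2}\rmd B(t)$ has a locally Lipschitz drift with linear growth. Its solution is therefore global, pathwise unique and measurable in the parameter, and it is reversible with respect to $p$. Take a stationary solution on $(-\infty,0]$. The drift equals $H(U_t)-(U_t-b)$, so
\[
\rmd\{e^t(U_t-b)\}=e^tH(U_t)\,\rmd t+e^t(2W)^{1/2}\rmd B(t)\;.
\]
Integrate over $(-\infty,0]$. The stochastic integral has law $N(0,W)$.
\end{proof}

\end{document}
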